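\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cal}{\mathcal C}
\newcommand{\idl}{\mathcal J}
\newcommand{\mean}{\mathfrak m}

\begin{document}

\title{Factorization in operator algebras and Lipschitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that every infinite von Neumann factor is a primary Banach space, and that under the
  continuum hypothesis so is the Calkin algebra. We also prove that $\Lip_0(X)$ is primary for every
  separable Banach space $X$ with the bounded approximation property, in particular for
  $X=\mathbb R^n$. The proofs extend the sieve argument by which Lechner treated $SL^\infty$.
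\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\noindent
Let $M$ be a \emph{factor}, that is, a von Neumann algebra with trivial center. We always assume
that $M$ is infinite dimensional. Thus $M$ is either of type $\mathrm{II}_1$, or it is
\emph{infinite}, meaning of type $\mathrm I_\infty$, $\mathrm{II}_\infty$ or $\mathrm{III}$. The
predual of $M$ need not be separable. We write $\sim$ and $\precsim$ for Murray--von Neumann
equivalence and subequivalence of projections, and refer to~\cite[Chapter~6]{KR} for their
properties. The \emph{Calkin algebra} is the quotient
\begin{equation*}
  \cal=B(\ell^2)/K(\ell^2)
\end{equation*}
of the bounded operators on the separable Hilbert space by the compact ones.

For a real Banach space $X$, the space $\Lip_0(X)$ consists of all $f:X\to\mathbb R$ with $f(0)=0$
and
\begin{equation*}
  \|f\|=\sup_{x\neq y}\frac{|f(x)-f(y)|}{\|x-y\|}<\infty.
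\end{equation*}
We identify it with the space of all Lipschitz functions modulo constants.

All these spaces are non-separable, and we regard them only as Banach spaces. An \emph{operator} is
a bounded linear map. It is \emph{not} assumed to be weak$^*$ continuous or completely bounded. A
Banach space $Z$ is \emph{primary} if in each decomposition $Z=Z_1\oplus Z_2$ into closed subspaces,
one of the summands is isomorphic to $Z$. The identity on $Z$ \emph{factors through} an operator $H$
\emph{with constant} $C$ if there is a commutative diagram
\begin{equation*}
  \vcenter{\xymatrix{Z \ar[r]^{\Id} \ar[d]_R & Z\\ Z \ar[r]_H & Z \ar[u]_S}}
  \qquad \|R\|\|S\|\le C.
\end{equation*}

\section{Main Results}\label{sec:results}

\noindent
Our first theorem says that an arbitrary operator on an infinite factor can be compressed almost to
a scalar on a complemented copy of that factor.

\begin{thm}\label{thm:factor}
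  Let $M$ be an infinite factor, or a $\mathrm{II}_1$ factor which admits an injective normal
  $*$-homomorphism $\theta:M\to M$ with $\theta(1)\neq1$. Let $T:M\to M$ be an operator and
  $\eta>0$. Then there are contractions $R,S:M\to M$ and a scalar $\lambda$ such that
  \begin{equation}\label{eq:scalar}
    SR=\Id\qquad\text{and}\qquad\|STR-\lambda\Id\|\le\eta.
  \end{equation}
  Moreover, the identity factors through $T$ or $\Id-T$ with constant $2+\eta$, and the Banach space
  $M$ is primary.
\end{thm}

The hypothesis on a $\mathrm{II}_1$ factor holds whenever its fundamental group is non-trivial, for
instance for every McDuff factor. The next result concerns a space which is not a dual.

\begin{thm}\label{thm:calkin}
  Let $T:\cal\to\cal$ be an operator and $\eta>0$. Then there are contractions $R,S:\cal\to\cal$ and
  a scalar $\lambda$ satisfying~\eqref{eq:scalar}, and the identity factors through $T$ or $\Id-T$
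  with constant $2+\eta$. If the continuum hypothesis holds, then $\cal$ is isomorphic to
  $\ell^\infty(\cal)$ and $\cal$ is primary.
\end{thm}

The same circle of ideas applies to Lipschitz functions.

\begin{thm}\label{thm:lip}
  Let $X$ be a separable Banach space with the bounded approximation property and $\dim X\ge2$.
  There is a constant $C$ such that for every operator $T$ on $\Lip_0(X)$ there are operators $R,S$
  on $\Lip_0(X)$ and a scalar $\lambda$ with
  \begin{equation*}
    SR=\Id,\qquad STR=\lambda\Id,\qquad\|R\|\|S\|\le C.
  \end{equation*}
  Consequently, $\Lip_0(X)$ is primary.
\end{thm}

In all three cases it follows that the algebra of operators on the space has a unique maximal ideal,
see~\cite[Section~2]{AK}. This conclusion does not require the continuum hypothesis.

The problem of determining which classical Banach spaces are primary goes back to
Lindenstrauss~\cite{Li71}; the known cases are catalogued by Acuaviva and Kania~\cite{AK}.
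Lindenstrauss~\cite{Li67} settled $\ell^\infty$, and with it
$\Lip_0(\mathbb R)=L^\infty(\mathbb R)$. Blower~\cite{Bl} proved that $B(\ell^2)$ is primary by
Bourgain's localization method~\cite{Bo}, which starts from a representation of the space as an
$\ell^\infty$-sum of finite dimensional spaces. Blower's theorem covers the factors that are known
to be isomorphic to $B(\ell^2)$. Among factors with separable predual, these include the injective
ones~\cite{CS89} and Pisier's seemingly injective ones~\cite{Pi}, such as the free group factors.
Both classes are defined by approximation properties, whereas Theorem~\ref{thm:factor} assumes none.
The commutative predecessor of Theorem~\ref{thm:calkin} is due to Drewnowski and Roberts~\cite{DR},
who showed that $\ell^\infty/c_0$ is primary under the continuum hypothesis. To our knowledge, the
problem was open for general infinite factors, for the Calkin algebra, and already for
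$\Lip_0(\mathbb R^2)$.

Our starting point is Lechner's proof that $SL^\infty$ is primary~\cite{Le}. Developing an idea
from~\cite{Li67}, he replaces localization by a \emph{sieve}. Many disjointly supported vectors
cannot all have a substantial effect, so one can pass to a piece of the space, still of full size,
whose \emph{entire unit ball} has a negligible effect. We run this argument along a decreasing
sequence of corners of a factor (Lemma~\ref{lem:sieve}), and along a sequence of scales in $X$
(Lemma~\ref{lem:scales}).

We do not know whether every $\mathrm{II}_1$ factor is primary. Nor do we know whether the continuum
hypothesis in Theorem~\ref{thm:calkin}, or the hypotheses on $X$ in Theorem~\ref{thm:lip}, can be
removed.

\section{Embeddings and projections}\label{sec:projections}

\noindent
This section provides the complemented subspaces that we need. First we record the standard way in
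which they are used.

\begin{lem}\label{lem:primary}
  Let $Z$ be a Banach space. Suppose that for every operator $T$ on $Z$ and every $\eta>0$ there are
  $R,S,\lambda$ satisfying~\eqref{eq:scalar} and $\|R\|\|S\|\le C$. Then for all such $T$ and
  $\eta$, the identity factors through $T$ or $\Id-T$ with constant $2C+\eta$. If in addition $Z$
  contains a complemented copy of $\ell^\infty(Z)$, then $Z\simeq\ell^\infty(Z)$ and $Z$ is primary.
\end{lem}

\begin{proof}
  Use~\eqref{eq:scalar} with a small error $\eta'<1/2$. Put $H=T$ if $|\lambda|\ge1/2$, and
  $H=\Id-T$ otherwise. Then $SHR$ is invertible and $\|(SHR)^{-1}\|\le(1/2-\eta')^{-1}$, which gives
  the first claim. If $Z\simeq\ell^\infty(Z)\oplus W$, then
  \begin{equation*}
    Z\simeq\ell^\infty(Z)\oplus\ell^\infty(Z)\oplus W\simeq\ell^\infty(Z)\oplus Z
    \simeq\ell^\infty(Z).
  \end{equation*}
  When $T$ is a projection, so is $H$, and $H(Z)$ contains a complemented copy of $Z$. Hence
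  $H(Z)\simeq Z$ by Pe{\l}czy\'nski's decomposition method~\cite{Pe}.
\end{proof}

\subsection{Large projections}\hfill\\
\noindent
A projection $p$ in an infinite factor is called \emph{large} if $p\sim1$. In a $\mathrm{II}_1$
factor, every non-zero projection is called large. All other projections are \emph{small}. Each
large projection is the sum of two large ones, and a projection subequivalent to a small one is
small. Let $\idl$ be the norm closure of
\begin{equation*}
  \idl_0=\{x\in M: x=xp\text{ for some small projection }p\}.
\end{equation*}
The following fact is well known.

\begin{lem}\label{lem:ideal}
  The set $\idl$ is a two-sided ideal. If $\pi:M\to M/\idl$ is the quotient map, then a projection
  $p$ is large if and only if $\pi(p)\ne0$.
\end{lem}

\begin{proof}
  We may assume that $M$ is infinite. The left and right supports of an element are equivalent, so
  $\idl_0$ is stable under multiplication from either side. For stability under addition we need
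  that $p\vee q$ is small if $p,q$ are small. Since $p\vee q-p\precsim q$, we may assume that $p,q$
  are orthogonal, and by comparison that $q\precsim p$. If $p+q\sim1$, then $p$ is infinite, hence
  properly infinite. This gives $1\sim p+q\precsim p$, which is impossible.

  If a projection $p$ lies in $\idl$, then $pxp$ is invertible in $pMp$ for some $x\in\idl_0$. Thus
  $p\in\idl_0$, and $p$ is small.
\end{proof}

For $M=B(\ell^2)$ we have $M/\idl=\cal$.

\subsection{Embeddings and projections in factors}\hfill\\
\noindent
We show that an estimate modulo $\idl$ on a large corner is enough to control a complemented copy of
all of $M$.

\begin{thm}\label{thm:embedding}
  Let $M$ be as in Theorem~\ref{thm:factor} and let $p\in M$ be large. Then there are contractions
  $B:M\to pMp$ and $Q:M\to M$ such that
  \begin{equation}\label{eq:embedding}
    QB=\Id\qquad\text{and}\qquad\|Qy\|\le\|\pi(y)\|,\quad y\in M.
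  \end{equation}
  Moreover, $M$ contains a complemented copy of $\ell^\infty(M)$.
\end{thm}

\begin{proof}
  Let $M$ be infinite. We first find isometries $(s_\xi:\xi<\kappa)$ in $M$ with orthogonal ranges,
  and an ultrafilter $\mathcal U$ on the cardinal $\kappa$, such that
  \begin{equation}\label{eq:vanish}
    \text{weak$^*$-}\lim_{\xi,\mathcal U}s_\xi^*qs_\xi=0
    \qquad\text{for every small projection $q$}.
  \end{equation}
  If $M$ is $\sigma$-finite, take any sequence of isometries with orthogonal ranges and any free
  ultrafilter. In this case small projections are finite. In type $\mathrm{III}$ they vanish. In the
  semifinite case the trace satisfies $\sum_\xi\tau(s_\xi^*qs_\xi)\le\tau(q)<\infty$,
  and~\eqref{eq:vanish} follows because $\tau$ is faithful and weak$^*$ lower semicontinuous.

  If $M$ is not $\sigma$-finite, write $1=\sum_{\alpha<\kappa}e_\alpha$ with non-zero
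  $\sigma$-finite projections $e_\alpha$. Then $\kappa$ is uncountable. Every sum of $\kappa$
  non-zero orthogonal projections is large. Indeed, split it into $\kappa$ sums of $\kappa$ terms.
  None of these is $\sigma$-finite, so each is infinite, and a $\sigma$-finite projection in a factor
  is subequivalent to every infinite one. In particular, a partition of the family $(e_\alpha)$ into
  $\kappa$ sets of cardinality $\kappa$ yields the isometries $s_\xi$. It also follows that a small
  projection $q$ is a sum of fewer than $\kappa$ many $\sigma$-finite projections. Each of them is
  orthogonal to all but countably many $s_\xi s_\xi^*$. Hence $s_\xi^*qs_\xi\neq0$ for fewer than
  $\kappa$ indices, and~\eqref{eq:vanish} holds for any ultrafilter whose members all have
  cardinality $\kappa$.

  Choose an isometry $u$ with $uu^*=p$ and put
  \begin{equation*}
    Bx=u\Big(\sum_{\xi<\kappa}s_\xi xs_\xi^*\Big)u^*,\qquad
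    Qy=\text{weak$^*$-}\lim_{\xi,\mathcal U}s_\xi^*u^*yus_\xi.
  \end{equation*}
  Then $QB=\Id$, and $Q$ is unital and completely positive. If $q$ is small, then $u^*qu$ is
  dominated by a small projection, so $Qq=0$. By the Schwarz inequality $Q$ vanishes on $\idl_0$,
  hence on $\idl$. This proves~\eqref{eq:embedding}.

  Now let $M$ be of type $\mathrm{II}_1$, so that $\idl=0$. By uniqueness of the trace,
  $\tau(\theta^n(1))=\tau(\theta(1))^n\to0$. For large $n$, a unitary conjugate $B$ of $\theta^n$
  therefore satisfies $e=B(1)\le p$. Put $Qy=B^{-1}\mathbb E(eye)$, where $\mathbb E$ is the trace
  preserving conditional expectation from $eMe$ onto $B(M)$.

  In either case, choose orthogonal large projections $p_1,p_2,\dots$ and associated maps
  $B_n,Q_n$. The contraction $(x_n)\mapsto\sum_nB_nx_n$ from $\ell^\infty(M)$ to $M$ has the left
  inverse $y\mapsto(Q_n(p_nyp_n))_n$.
\end{proof}

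\subsection{Embeddings and projections in the Calkin algebra}\hfill\\
\noindent
Let $\mathcal D$ be the quotient of $\ell^\infty(B(\ell^2))$ by the ideal of norm null sequences of
compact operators. Since injective $*$-homomorphisms are isometric, the norm of the class of $(x_n)$
in $\mathcal D$ is
\begin{equation}\label{eq:norm-D}
  \max\Big(\limsup_n\|x_n\|,\ \sup_n\|\pi(x_n)\|\Big).
\end{equation}
Put $W=\ell^\infty(\cal)$, and let $\sigma:\mathcal D\to W$ be induced by
$(x_n)\mapsto(\pi(x_n))$. A \emph{lifting} of a subspace $Y\subset W$ is a linear contraction
$L:Y\to\mathcal D$ with $\sigma Ly=y$ for all $y\in Y$.

A subspace $Y\subset W$, not necessarily closed, is \emph{locally complemented} if for each finite
dimensional $E\subset W$ and each $\varepsilon>0$ there is a linear map $\rho:E\to Y$ which fixes
$E\cap Y$ and has norm at most $1+\varepsilon$. The union of a chain of such subspaces is again
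locally complemented. By~\cite{HM,SY}, every separable subspace of a Banach space $W$ lies in a
closed separable subspace $Y$ which admits a norm one linear extension operator $Y^*\to W^*$. By the
principle of local reflexivity, such a $Y$ is locally complemented.

The next lemma uses the technique for gluing liftings from Arveson~\cite{Ar}.

\begin{lem}\label{lem:extension}
  Let $Y\subset Y'\subset W$ be separable subspaces, with $Y$ locally complemented. Then every
  lifting $L$ of $Y$ extends to a lifting of $Y'$.
\end{lem}

\begin{proof}
  By~\cite{Ar}, $K(\ell^2)$ has an approximate unit $(e_i)$ of positive contractions with
  $\|e_ix-xe_i\|\to0$ for all $x\in B(\ell^2)$. We claim that
  \begin{equation}\label{eq:glue}
    \limsup_i\|(1-e_i)x+e_iy\|\le\max(\|\pi(x)\|,\|y\|),\qquad x,y\in B(\ell^2).
  \end{equation}
  Up to an error tending to zero, the operator on the left equals
  $(1-e_i)^{1/2}x(1-e_i)^{1/2}+e_i^{1/2}ye_i^{1/2}$, whose norm is at most $\max(\|x\|,\|y\|)$. A
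  compact perturbation of $x$ does not change the left side of~\eqref{eq:glue}, so the claim follows.

  Choose finite dimensional spaces $E_1\subset E_2\subset\cdots\subset Y'$ such that their union $E$
  is dense in $Y'$ and $E\cap Y$ is dense in $Y$. Let $\rho_k:E_k\to Y$ fix $E_k\cap Y$, with
  $\|\rho_k\|\le1+1/k$. Using a Hamel basis, choose linear maps $L_n:Y\to B(\ell^2)$ such that
  $(L_ny)_n$ represents $Ly$. By~\eqref{eq:norm-D} and compactness of the unit ball of $E_k$, we have
  $\limsup_n\|L_n\rho_k\|\le1+1/k$ for each $k$. Hence there is a sequence $k(n)\to\infty$ such that
  the maps
  \begin{equation*}
    b_n=L_n\rho_{k(n)}:E_{k(n)}\to B(\ell^2)
  \end{equation*}
  satisfy $\limsup_n\|b_n\|\le1$.

  Extend the restriction of $L_n$ to $E_{k(n)}\cap Y$ to a linear map $a_n:E_{k(n)}\to B(\ell^2)$
  such that $\pi(a_nw)=w_n$, the $n$-th coordinate of $w$. By~\eqref{eq:glue} and compactness, there
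  is an index $i=i(n)$ for which
  \begin{equation*}
    c_nw=(1-e_i)\,a_nw+e_i\,b_nw,\qquad w\in E_{k(n)},
  \end{equation*}
  satisfies $\|c_n\|\le\max(1,\|b_n\|)+1/n$. Note that $\pi(c_nw)=w_n$, and that $c_n=L_n$ on
  $E_{k(n)}\cap Y$.

  For $w\in E$, the element $c_nw$ is defined for all but finitely many $n$. Fill the remaining
  coordinates with arbitrary representatives of $w_n$. The class $L'w\in\mathcal D$ of the resulting
  sequence does not depend on these choices. The map $L'$ is linear, it is a lifting of $E$
  by~\eqref{eq:norm-D}, and it agrees with $L$ on $E\cap Y$. Its continuous extension to $Y'$ is as
  required.
\end{proof}

\begin{thm}\label{thm:calkin-sum}
  Under the continuum hypothesis, $\cal$ contains a complemented copy of $\ell^\infty(\cal)$.
\end{thm}

\begin{proof}
  The space $W$ has the cardinality of the continuum, so we can write
  $W=\{w^\alpha:\alpha<\omega_1\}$. Put $Y_0=\{0\}$, let $Y_{\alpha+1}$ be a separable locally
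  complemented subspace containing $Y_\alpha$ and $w^\alpha$, and take unions at limit ordinals.
  Transfinite induction with Lemma~\ref{lem:extension} gives a lifting $L$ of $W$.

  Let $(s_n)$ be isometries of $\ell^2$ with orthogonal ranges. The formula
  $(x_n)\mapsto\pi(\sum_ns_nx_ns_n^*)$ defines a contraction $\iota:\mathcal D\to\cal$, and
  $Pa=(\pi(s_n)^*a\pi(s_n))_n$ defines a contraction $P:\cal\to W$. Since $P\iota=\sigma$, we have
  $P\iota L=\Id_W$.
\end{proof}

\section{Factorization of the identity on factors and on the Calkin algebra}\label{sec:factor}

\noindent
Throughout this section $M$ is a factor and $\pi:M\to M/\idl$ is the map from
Lemma~\ref{lem:ideal}. We work with operators from $M$ to $M/\idl$, which lets us treat
Theorems~\ref{thm:factor} and~\ref{thm:calkin} together.

\subsection{Almost-annihilating corners}\hfill\\
\noindent
The following sieve is the central step. It produces a large corner on which a given operator almost
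preserves left and right supports.

\begin{lem}\label{lem:sieve}
  Let $T:M\to M/\idl$ be an operator and $\eta>0$. Then there are large projections $p,q\in M$ such
  that
  \begin{equation}\label{eq:sieve}
    \|T(x)\pi(f)\|\le\eta\|x\|\qquad\text{and}\qquad\|\pi(e)T(x)\|\le\eta\|x\|
  \end{equation}
  whenever $x\in pMq$, and $e\le p$, $f\le q$ are large projections with $ex=0=xf$.
\end{lem}

\begin{proof}
  Assume that no such pair exists. Starting from $p_0=q_0=1$, we construct decreasing sequences of
  large projections $(p_j)$ and $(q_j)$. Given $p_{j-1},q_{j-1}$, there are
  $x_j\in p_{j-1}Mq_{j-1}$ of norm one and large projections $e\le p_{j-1}$, $f\le q_{j-1}$ with
  $ex_j=0=x_jf$ which violate~\eqref{eq:sieve}.

  Suppose that the first inequality fails. Write $T(x_j)=\pi(y)$, and let $q_j\le f$ be the spectral
  projection of $fy^*yf$ for the interval $(\eta^2,\infty)$. Since $\|\pi(fy^*yf)\|>\eta^2$, we have
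  $\pi(q_j)\ne0$, so $q_j$ is large. We put $p_j=e$ and note that
  \begin{equation}\label{eq:right}
    \pi(q_j)T(x_j)^*T(x_j)\pi(q_j)\ge\eta^2\pi(q_j).
  \end{equation}
  If only the second inequality fails, we put $q_j=f$ and obtain in the same way a large $p_j\le e$
  with
  \begin{equation}\label{eq:left}
    \pi(p_j)T(x_j)T(x_j)^*\pi(p_j)\ge\eta^2\pi(p_j).
  \end{equation}

  Fix an integer $k>\|T\|^2/\eta^2$. By symmetry we may assume that~\eqref{eq:right} holds for at
  least $k$ of the indices $j\le2k$. Compressing these inequalities by the non-zero projection
  $\pi(q_{2k})$ gives
  \begin{equation}\label{eq:lower}
    \Big\|\sum_{j=1}^{2k}T(x_j)^*T(x_j)\Big\|\ge k\eta^2.
  \end{equation}
  On the other hand, $x_j\in(p_{j-1}-p_j)M(q_{j-1}-q_j)$. Thus
  $x_\varepsilon=\sum_{j\le2k}\varepsilon_jx_j$ has norm one for all signs $\varepsilon_j=\pm1$.
  Averaging over the signs, we obtain
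  \begin{equation*}
    \sum_{j=1}^{2k}T(x_j)^*T(x_j)
    =\mathbb E_\varepsilon\,T(x_\varepsilon)^*T(x_\varepsilon)\le\|T\|^2.
  \end{equation*}
  This contradicts~\eqref{eq:lower}.
\end{proof}

\begin{rem}
  In the sieve of~\cite{Le}, disjoint inputs add up as in $\ell^2$, while their effects on one fixed
  functional add up as in $\ell^1$. Here the inputs add up as in $\ell^\infty$ and the effects as in
  $\ell^2$, so the same number $\|T\|^2/\eta^2$ appears. The fixed functional is replaced by a
  shrinking projection, which is why the conclusion holds in operator norm. For $\ell^\infty/c_0$,
  compare the passage to smaller clopen sets in~\cite{DR}.
\end{rem}

\subsection{Diagonalization of operators on factors}\hfill\\
\noindent
An operator which almost preserves supports is almost a bimodule map, and therefore almost a scalar.
A related passage from a norm increment to a module property, for completely bounded maps, occurs in
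the work of Christensen and Sinclair~\cite{CS95}.

\begin{thm}\label{thm:diag}
  Let $T:M\to M/\idl$ be an operator and $\eta>0$. Then there are a large projection $p$, a partial
  isometry $v\in M$ with $v^*v=p$, and a scalar $\lambda$ such that
  \begin{equation}\label{eq:diag}
    \|\pi(p)T(xv^*)\pi(v)-\lambda\pi(x)\|\le\eta\|x\|,\qquad x\in pMp.
  \end{equation}
\end{thm}

\begin{proof}
  Apply Lemma~\ref{lem:sieve} with $\delta=\eta/48$ in place of $\eta$. Its conclusion passes to
  large subprojections of $p$ and $q$, so we may assume that $p\sim q$. Choose $v$ with $v^*v=p$ and
  $vv^*=q$. Put $N=pMp$ and
  \begin{equation*}
    U:N\to\pi(N),\qquad U(x)=\pi(p)T(xv^*)\pi(v).
  \end{equation*}
  Let $x\in N$, and let $e,f\in N$ be large projections with $ex=0=xf$. Applying~\eqref{eq:sieve} to
  $xv^*$, $e$ and $vfv^*$ gives
  \begin{equation}\label{eq:support}
    \|U(x)\pi(f)\|\le\delta\|x\|\qquad\text{and}\qquad\|\pi(e)U(x)\|\le\delta\|x\|.
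  \end{equation}

  Write $p=e_1+e_2$ with $e_1,e_2$ large. For \emph{every} projection $f\in N$ and every $x\in N$
  with $xf=0$, we have $\|U(x)\pi(f)\|\le2\delta\|x\|$. If $f$ is small, this holds because
  $\pi(f)=0$. If $f$ is large, apply~\eqref{eq:support} to $e_1x$ and to $e_2x$.

  Put $z=U(p)$. For each projection $f\in N$, the identity
  \begin{equation*}
    U(f)-z\pi(f)=U(f)\pi(p-f)-U(p-f)\pi(f)
  \end{equation*}
  now shows that $\|U(f)-z\pi(f)\|\le4\delta$. A positive contraction in $N$ has the form
  $\sum_{n\ge1}2^{-n}f_n$ with projections $f_n$. An arbitrary contraction is a combination of four
  positive ones with unimodular coefficients. Together with the symmetric argument on the left, this
  yields
  \begin{equation}\label{eq:module}
    \|U(x)-z\pi(x)\|\le16\delta\|x\|,\qquad\|U(x)-\pi(x)z\|\le16\delta\|x\|,\qquad x\in N.
  \end{equation}
  In particular, $\|z-\pi(u)z\pi(u)^*\|\le32\delta$ for all unitaries $u\in N$.

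  Write $z=\pi(y)$ with $y\in N$. Since $N$ is a factor, Dixmier's approximation
  theorem~\cite[Section~8.3]{KR} says that the norm closed convex hull of the elements $uyu^*$
  contains a scalar multiple $\lambda p$ of the unit. Thus $\|z-\lambda\pi(p)\|\le32\delta$,
  and~\eqref{eq:module} gives $\|U(x)-\lambda\pi(x)\|\le48\delta\|x\|$.
\end{proof}

\subsection{Factors are primary -- Proof of Theorem~\ref{thm:factor}}\hfill\\
\noindent
Apply Theorem~\ref{thm:diag} to $\pi\circ T$ to obtain $p,v,\lambda$. Let $B,Q$ be given by
Theorem~\ref{thm:embedding} for this $p$, and define the contractions
\begin{equation*}
  Rx=(Bx)v^*\qquad\text{and}\qquad Sy=Q(pyv).
\end{equation*}
Then $SR=QB=\Id$. By~\eqref{eq:embedding} and~\eqref{eq:diag},
\begin{equation*}
  \|STRx-\lambda x\|\le\big\|\pi\big(pT((Bx)v^*)v-\lambda Bx\big)\big\|\le\eta\|x\|.
\end{equation*}
This is~\eqref{eq:scalar}. The remaining assertions follow from Lemma~\ref{lem:primary} and
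Theorem~\ref{thm:embedding}.\hfill\qedsymbol

\subsection{The Calkin algebra -- Proof of Theorem~\ref{thm:calkin}}\hfill\\
\noindent
Apply Theorem~\ref{thm:diag} to $M=B(\ell^2)$ and $T\circ\pi$. Choose an isometry $u$ with $uu^*=p$
and put
\begin{equation*}
  Ra=\pi(u)\,a\,\pi(vu)^*\qquad\text{and}\qquad Sa=\pi(u)^*a\,\pi(vu),\qquad a\in\cal.
\end{equation*}
Since $vu$ is also an isometry, $SR=\Id$. If $a=\pi(x)$, then~\eqref{eq:diag} applied to $uxu^*$
gives $\|STRa-\lambda a\|\le\eta\|x\|$. Taking the infimum over the representatives $x$ of $a$
proves~\eqref{eq:scalar}. Lemma~\ref{lem:primary} and Theorem~\ref{thm:calkin-sum} complete the
proof.\hfill\qedsymbol

\section{Factorization of the identity on Lipschitz spaces}\label{sec:lip}

\noindent
For $z\in X$ and $r>0$, the formula
\begin{equation*}
  (D_{z,r}g)(x)=r\,g\big((x-z)/r\big)
\end{equation*}
defines a surjective isometry of the Lipschitz functions modulo constants. Given an operator $T$ on
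$\Lip_0(X)$, we write $T_{z,r}=D_{z,r}^{-1}TD_{z,r}$. We show that a suitable $T_{z,r}$ acts like a
scalar on a prescribed finite set. We then assemble infinitely many such pieces by the inductive
scheme of~\cite{Le}.

\subsection{Almost-annihilating scales}\hfill\\
\noindent
For $a,b\in X$ and $\delta,\rho>0$, let $\mathcal G(a,b)$ denote the space of Lipschitz functions
that vanish on $\{x:\|x\|\ge\rho\}$ and at all points within distance $\delta$ of the segment
$[a,b]$. The use of an invariant mean on $X$ in the next proof goes back to
Lindenstrauss~\cite{Li64}.

\begin{lem}\label{lem:scales}
  Let $T$ be an operator on $\Lip_0(X)$, let $\delta,\rho>0$, and let finitely many pairs $(a,b)$ in
  $X$ be given. Then there are $z\in X$ and $r>0$ such that for each of these pairs
  \begin{equation}\label{eq:local}
    |T_{z,r}g(b)-T_{z,r}g(a)|\le\delta\|g\|,\qquad g\in\mathcal G(a,b).
  \end{equation}
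\end{lem}

\begin{proof}
  Choose an integer $N\ge2$ with $\delta N\ge\rho+\|a\|+\|b\|$ for all given pairs. Let $\mean$ be a
  translation invariant mean on the bounded functions on the abelian group $X$. Fix one pair, put
  $v=b-a$, and define
  \begin{equation*}
    \omega_k(z)=\sup\big\{|T_{z,N^k}g(b)-T_{z,N^k}g(a)|:g\in\mathcal G(a,b),\ \|g\|\le1\big\}.
  \end{equation*}
  It suffices to prove
  \begin{equation}\label{eq:summable}
    \sum_{k=1}^\infty\mean(\omega_k)\le4\|T\|\|v\|.
  \end{equation}
  Indeed, for large $k$ the sum of the functions $\omega_k$ over all given pairs then has mean less
  than $\delta$, and so it is less than $\delta$ at some point $z$.

  For each $z,k$ choose an admissible $g$ attaining at least half of $\omega_k(z)$, and put
  $g_{z,k}=D_{z,N^k}g$. With the notation $\partial h(w)=h(w+v)-h(w)$, telescoping gives
  \begin{equation*}
    \omega_k(z)\le\frac2{N^k}\sum_{0\le j<N^k}|\partial Tg_{z,k}(z+N^ka+jv)|.
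  \end{equation*}
  We apply $\mean$ and substitute $w=z+N^ka+jv$ in each term, obtaining
  \begin{equation}\label{eq:mean}
    \mean(\omega_k)\le2\,\mean_w\Big(\max_{0\le j<N^k}|\partial Tg_{w-N^ka-jv,k}(w)|\Big).
  \end{equation}

  Fix $w$, and let $h_k$ be one of the functions $g_{w-N^ka-jv,k}$ for which this maximum is
  attained. Under the rescaling, $w$ corresponds to the point $a+jN^{-k}v$ of $[a,b]$. Hence $h_k$
  vanishes outside the annulus
  \begin{equation*}
    \{x:\delta N^k<\|x-w\|<\delta N^{k+1}\}.
  \end{equation*}
  These annuli are disjoint, so every finite sum $\sum_k\pm h_k$ has norm at most $2$. A suitable
  choice of signs gives $\sum_k|\partial Th_k(w)|\le2\|T\|\|v\|$. Summing~\eqref{eq:mean} over any
  finite set of indices $k$ now proves~\eqref{eq:summable}.
\end{proof}

\subsection{Diagonalization of operators on a finite set}\hfill\\
\noindent
By~\eqref{eq:local}, the increment of $T_{z,r}g$ along a path essentially depends only on the
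behavior of $g$ near that path. Comparing two different paths, we find that it depends only on the
values of $g$ at the endpoints.

\begin{thm}\label{thm:finite}
  Let $\dim X\ge2$, let $T$ be an operator on $\Lip_0(X)$, let $F\subset X$ be finite and let
  $\eta>0$. Then there are operators $A,B$ on $\Lip_0(X)$ with $\|A\|\le2$, $\|B\|\le1$, and a scalar
  $\lambda$ such that
  \begin{equation*}
    BAf(y)=f(y)\qquad\text{and}\qquad|BTAf(y)-\lambda f(y)|\le\eta\|f\|
  \end{equation*}
  for all $y\in F$ and $f\in\Lip_0(X)$.
\end{thm}

\begin{proof}
  By enlarging $F$ and rescaling, we may assume that $\|T\|\le1$, that $F$ lies in the unit ball, and
  that $F$ contains $0$ and a point $y_1\ne0$. Let $d$ be the smallest norm of a non-zero element of
  $F$. Choose $0<\delta<1/9$ with $400\delta(1+2/d)\le\eta$, and put $\rho=e^{1/\delta}$. Define
  \begin{equation*}
    \chi(x)=\big(1-\delta\log\max(\|x\|,1)\big)_+.
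  \end{equation*}
  If $\|x\|\le\|y\|$, then $|\chi(x)-\chi(y)|\le\delta\|x-y\|/\max(\|x\|,1)$. Hence
  \begin{equation}\label{eq:cutoff}
    \|\chi\|\le\delta\qquad\text{and}\qquad\|\chi f\|\le(1+\delta)\|f\|,\quad f\in\Lip_0(X).
  \end{equation}

  For each pair of distinct points $a,b\in F$, choose a point $c$ with $\|c-a\|=1$ whose distance to
  the line through $a$ and $b$ equals $1$. Such a point exists in any plane containing that line, and
  it satisfies $\|c-b\|\le3$. Put
  \begin{equation*}
    a'=a+9\delta(c-a)\qquad\text{and}\qquad b'=b+9\delta(c-b).
  \end{equation*}
  Apply Lemma~\ref{lem:scales} to all the pairs $(a,b)$, $(a',c)$ and $(c,b')$, and write
  $V=T_{z,r}$.

  Let $g$ vanish at $a$, at $b$ and on $\{x:\|x\|\ge\rho\}$, with $\|g\|\le1$. We split it by putting
  \begin{equation*}
    u=4\big(\dist(\cdot,[a,b])-\delta\big)_+,\qquad g_1=\max(-u,\min(g,u)),\qquad g_2=g-g_1.
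  \end{equation*}
  Then $\|g_1\|\le4$, $\|g_2\|\le5$ and $g_1\in\mathcal G(a,b)$. Suppose that $x$ is within distance
  $\delta$ of $a+t(c-a)$ or of $b+t(c-b)$, where $9\delta\le t\le1$. Then
  \begin{equation*}
    |g(x)|\le3t+\delta\le4(t-2\delta)\le u(x),
  \end{equation*}
  so $g_2(x)=0$. Thus $g_2\in\mathcal G(a',c)\cap\mathcal G(c,b')$. We estimate $Vg_1$ along $[a,b]$
  and $Vg_2$ along the path $a,a',c,b',b$. On the first and last segments of this path we use
  $\|V\|\le1$, and elsewhere we use~\eqref{eq:local}. The result is
  \begin{equation}\label{eq:endpoints}
    |Vg(b)-Vg(a)|\le4\delta+5(9\delta+\delta+\delta+27\delta)=194\delta.
  \end{equation}

  Define $Af=D_{z,r}(\chi f)$ and $B=D_{z,r}^{-1}$, so that $BAf=\chi f$ agrees with $f$ on $F$. Put
  $U=BTA$, that is, $Uf=V(\chi f)$. Suppose that $\|f\|\le1$ and $f(a)=f(b)$. By~\eqref{eq:cutoff},
  the function $g=\chi f-f(a)\chi$ has norm at most $2$, and $\|f(a)\chi\|\le\delta$. Since $g$
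  vanishes at $a$ and $b$, estimate~\eqref{eq:endpoints} gives
  \begin{equation}\label{eq:equal}
    |Uf(b)-Uf(a)|\le400\delta\|f\|\qquad\text{whenever $a,b\in F$ and $f(a)=f(b)$}.
  \end{equation}

  Finally, let $h(x)=\min(\|x\|/d,1)$ and $\lambda=Uh(y_1)$. Let $\|f\|\le1$ and
  $y\in F\setminus\{0\}$. The function $f-f(y)h$ vanishes at $0$ and at $y$, and $h(y)=h(y_1)$. Two
  applications of~\eqref{eq:equal} yield
  \begin{equation*}
    |Uf(y)-\lambda f(y)|\le|Uf(y)-f(y)Uh(y)|+|Uh(y)-Uh(y_1)|\le400\delta(1+2/d).\qedhere
  \end{equation*}
\end{proof}

\subsection{$\Lip_0(X)$ is primary -- Proof of Theorem~\ref{thm:lip}}\hfill\\
\noindent
Put $Z=\Lip_0(X)$. We use two results on its predual, the Lipschitz-free space $\mathcal F(X)$.
Kaufmann~\cite{Ka} proved that $\mathcal F(X)\simeq\ell^1(\mathcal F(X))$, and so
$Z\simeq\ell^\infty(Z)$. Godefroy and Kalton~\cite{GK} proved that $\mathcal F(X)$ has the bounded
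approximation property if $X$ does. As $X$ is separable, taking adjoints gives $\beta\ge1$ and finite
rank operators $P_i$ on $Z$ with
\begin{equation*}
  \|P_i\|\le\beta\qquad\text{and}\qquad\lim_{i\to\infty}P_if(y)=f(y),\quad f\in Z,\ y\in X.
\end{equation*}
In view of Lemma~\ref{lem:primary}, it suffices to find, for each operator $T$ on $\ell^\infty(Z)$,
operators $R:Z\to\ell^\infty(Z)$ and $S:\ell^\infty(Z)\to Z$ with $SR=\Id$, $STR=\lambda\Id$ and
$\|R\|\|S\|\le2\beta$.

Let $T_n:Z\to Z$ be the $n$-th diagonal block of $T$. Fix a dense sequence $(y_i)$ in
$X\setminus\{0\}$ and put $F_i=\{y_1,\dots,y_i\}$.

\subsubsection*{Inductive construction}
We start with $\Lambda_1=\mathbb N$. At step $i$ we are given an infinite set $\Lambda_i$ and finite
rank operators $R_1,\dots,R_{i-1}:Z\to\ell^\infty(Z)$, whose sum we denote by $R_{<i}$. For each
$n\in\Lambda_i$, Theorem~\ref{thm:finite} applied to $T_n$, $F_i$ and $1/i$ provides
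$A_n,B_n,\lambda_n$. Testing with $f(x)=\|x\|$ shows that $|\lambda_n|\le2\|T\|+1/\|y_1\|$. For
$y\in F_i$ and $\Gamma\subset\mathbb N$ define
\begin{align*}
  \varphi_{n,y}(g)&=\big(B_n(Tg)_n\big)(y),\qquad g\in\ell^\infty(Z),\\
  \nu_n(\Gamma)&=\sum_{y\in F_i}
  \sup\big\{|\varphi_{n,y}(g)|:\|g\|\le1,\ g_l=0\text{ for }l\notin\Gamma\big\}.
\end{align*}
For pairwise disjoint sets $\Gamma_j$ we have
\begin{equation}\label{eq:disjoint}
  \sum_j\nu_n(\Gamma_j)\le\|T\|\sum_{y\in F_i}\|y\|,
\end{equation}
and this bound does not depend on $n$.

\subsubsection*{Choosing two coordinates}
The functionals $\varphi_{n,y}\circ R_{<i}$ form a bounded subset of a finite dimensional space.
Hence there is an infinite set $\Lambda'\subset\Lambda_i$ with
\begin{equation}\label{eq:past}
  \|(\varphi_{m,y}-\varphi_{n,y})\circ R_{<i}\|\le1/i,\qquad m,n\in\Lambda',\ y\in F_i.
\end{equation}
Averaging over the pairs in a large finite subset of $\Lambda'$ and using~\eqref{eq:disjoint}, we
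find distinct $m,n\in\Lambda'$ such that
\begin{equation}\label{eq:present}
  \nu_m(\{n\})+\nu_n(\{m\})\le1/i.
\end{equation}
Let $R_if$ have the entry $A_mP_if$ in coordinate $m$, the entry $-A_nP_if$ in coordinate $n$, and
zeros elsewhere. Put
\begin{equation*}
  S_ig=\tfrac12(B_mg_m-B_ng_n)\qquad\text{and}\qquad\mu_i=\tfrac12(\lambda_m+\lambda_n).
\end{equation*}

\subsubsection*{Choosing the set $\Lambda_{i+1}$}
Split $\Lambda_i\setminus\{m,n\}$ into infinitely many infinite sets. By~\eqref{eq:disjoint}, one of
them, which we call $\Lambda_{i+1}$, satisfies
\begin{equation}\label{eq:future}
  \nu_m(\Lambda_{i+1})+\nu_n(\Lambda_{i+1})\le1/i.
\end{equation}

\subsubsection*{Conclusion}
The operators $R_i$ use disjoint sets of coordinates. Their coordinatewise sum $R$ therefore has norm
at most $2\beta$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. The $S_i$ are contractions and
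the $\mu_i$ are bounded, so
\begin{equation*}
  Sg(y)=\lim_{i,\mathcal U}S_ig(y)\qquad\text{and}\qquad\lambda=\lim_{i,\mathcal U}\mu_i
\end{equation*}
define a contraction $S:\ell^\infty(Z)\to Z$ and a scalar $\lambda$.

Let $\|f\|\le1$ and $y\in F_i$. Then $S_iRf(y)=P_if(y)$. Write $Rf=R_{<i}f+R_if+g$, where $g$ is
supported on $\Lambda_{i+1}$ and $\|g\|\le2\beta$. In the notation of step $i$,
\begin{equation*}
  S_iTRf(y)=\tfrac12(\varphi_{m,y}-\varphi_{n,y})(R_{<i}f+R_if+g).
\end{equation*}
By~\eqref{eq:past}, the first summand contributes at most $1/(2i)$ in modulus. By~\eqref{eq:future},
the last one contributes at most $\beta/i$. The contribution of $R_if$ consists of two cross terms,
which total at most $\beta/i$ by~\eqref{eq:present}, and of
\begin{equation*}
  \tfrac12\big(B_mT_mA_mP_if(y)+B_nT_nA_nP_if(y)\big),
\end{equation*}
which is within $\beta/i$ of $\mu_iP_if(y)$. Altogether,
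\begin{equation*}
  |S_iTRf(y)-\mu_iP_if(y)|\le4\beta/i.
\end{equation*}
Passing to the limit along $\mathcal U$ gives $SRf=f$ and $STRf=\lambda f$ at all points $y_j$, and
by continuity on all of $X$.\hfill\qedsymbol

\begin{thebibliography}{99}

\bibitem{AK} A.~Acuaviva and T.~Kania, \emph{Primariness and the primary factorisation property},
  arXiv:2605.21711 (2026).

\bibitem{Ar} W.~Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. \textbf{44}
  (1977), 329--355.

\bibitem{Bl} G.~Blower, \emph{The Banach space $B(l^2)$ is primary}, Bull. London Math. Soc.
  \textbf{22} (1990), 176--182.

\bibitem{Bo} J.~Bourgain, \emph{On the primarity of $H^\infty$-spaces}, Israel J. Math. \textbf{45}
  (1983), 329--336.

\bibitem{CS89} E.~Christensen and A.~M. Sinclair, \emph{Completely bounded isomorphisms of injective
    von Neumann algebras}, Proc. Edinburgh Math. Soc. \textbf{32} (1989), 317--327.

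\bibitem{CS95} E.~Christensen and A.~M. Sinclair, \emph{Module mappings into von Neumann algebras
    and injectivity}, Proc. London Math. Soc. \textbf{71} (1995), 618--640.

\bibitem{DR} L.~Drewnowski and J.~W. Roberts, \emph{On the primariness of the Banach space
    $l_\infty/c_0$}, Proc. Amer. Math. Soc. \textbf{112} (1991), 949--957.

\bibitem{GK} G.~Godefroy and N.~J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math.
  \textbf{159} (2003), 121--141.

\bibitem{HM} S.~Heinrich and P.~Mankiewicz, \emph{Applications of ultrapowers to the uniform and
    Lipschitz classification of Banach spaces}, Studia Math. \textbf{73} (1982), 225--251.

\bibitem{KR} R.~V. Kadison and J.~R. Ringrose, \emph{Fundamentals of the theory of operator
    algebras, Vol.~II}, Academic Press, 1986.

\bibitem{Ka} P.~L. Kaufmann, \emph{Products of Lipschitz-free spaces and applications}, Studia Math.
  \textbf{226} (2015), 213--227.

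\bibitem{Le} R.~Lechner, \emph{Factorization in $SL^\infty$}, arXiv:1611.00622 (2016).

\bibitem{Li64} J.~Lindenstrauss, \emph{On nonlinear projections in Banach spaces}, Michigan Math. J.
  \textbf{11} (1964), 263--287.

\bibitem{Li67} J.~Lindenstrauss, \emph{On complemented subspaces of $m$}, Israel J. Math. \textbf{5}
  (1967), 153--156.

\bibitem{Li71} J.~Lindenstrauss, \emph{Decomposition of Banach spaces}, Indiana Univ. Math. J.
  \textbf{20} (1971), 917--919.

\bibitem{Pe} A.~Pe{\l}czy\'nski, \emph{Projections in certain Banach spaces}, Studia Math.
  \textbf{19} (1960), 209--228.

\bibitem{Pi} G.~Pisier, \emph{Seemingly injective von Neumann algebras}, Acta Math. Sci. \textbf{41}
  (2021).

\bibitem{SY} B.~Sims and D.~Yost, \emph{Linear Hahn--Banach extension operators}, Proc. Edinburgh
  Math. Soc. \textbf{32} (1989), 53--57.

\end{thebibliography}

\end{document}
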